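\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{introdefinition}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\n}{\boldsymbol{n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cmcone}{\mbox{CMC-$1$}}
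\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Closed CMC surfaces with bounded area]{Closed surfaces of constant mean curvature\\ in Euclidean 3-space\\ with bounded area and arbitrarily large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the known constructions of closed immersed surfaces of mean curvature one in Euclidean $3$-space, the area tends to infinity with the genus. We show that the area does not in fact bound the genus. Every sufficiently large odd genus is realized with area less than $16\pi$, which is twice the lower bound valid for all non-spherical examples. More generally, for each $m\geq2$, every large genus congruent to $1$ modulo $m$ is realized with area less than $4\pi(m+2)$.

The surfaces are deformations of minimal surfaces defined on cyclic coverings of a four-punctured sphere. As the genus grows, they converge to a loop of a nodoid together with two spherical caps of multiplicity $m$.
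\end{abstract}
\maketitle

\section*{Introduction}

A closed oriented surface immersed in Euclidean $3$-space $\R^3$ has constant mean curvature when its area is stationary under volume-preserving variations. After a homothety the mean curvature is $H=1$, and we call such a surface, if connected, a \emph{closed \cmcone{} surface}. Its area is equal to the scale-invariant energy $\int H^2\,dA$.

The unit sphere is the only example of genus zero (Hopf \cite{H}) and the only embedded one (Alexandrov \cite{A}). Wente \cite{W} found tori. Kapouleas obtained every genus $g\geq3$ by joining spheres with Delaunay surfaces \cite{K1}, and every genus $g\geq 2$ by fusing Wente tori \cite{K2}. Another construction is due to Jleli and Pacard \cite{JP}, and Gro\ss e-Brauckmann and Polthier \cite{GP} found small examples numerically. All these surfaces of higher genus are assembled from pieces of definite size, and the genus is limited by the number of pieces. So their area tends to infinity with the genus.

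\begin{introdefinition}
We denote by $\A(g)$ the infimum of the areas of closed \cmcone{} surfaces of genus $g$ in $\R^3$. Branch points are not allowed.
\end{introdefinition}

A closed immersed surface which is not embedded satisfies $\int H^2dA\geq8\pi$ (Li and Yau \cite{LY}). Hence $\A(g)\geq8\pi$ for $g\geq1$. In the $3$-sphere, Lawson's minimal surfaces $\xi_{g,1}$ have arbitrary genus and area less than $8\pi$ (see \cite{L,Ku}), and for large $g$ they have deformations of constant mean curvature \cite{HHT}. The Euclidean counterpart is the following.

\begin{question}
Is the genus of a closed \cmcone{} surface in $\R^3$ bounded in terms of its area? That is, does $\A(g)$ tend to infinity with $g$?
\end{question}

To our knowledge this has been open. We answer it in the negative:

\begin{introtheorem}\label{thm:A}
For every sufficiently large odd integer $g$,
\[
 8\pi\leq \A(g)<16\pi .
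\]
Consequently, $\A(g)$ is bounded on the set of all positive odd integers.
\end{introtheorem}

This is the case $m=2$ of the next result. In Section~\ref{sec:limit} we define, for each $m\geq 2$, a piece $\mathcal N_m$ of a nodoid and two caps $\mathcal C_m^{\pm}$ of unit spheres, all bounded by one circle.

\begin{introtheorem}\label{thm:B}
Let $m\geq2$ be an integer. For every sufficiently large $g\equiv1\pmod m$ there exists a closed \cmcone{} surface $\Sigma_{m,g}$ of genus $g$ in $\R^3$ which is invariant under a rotation of order $g+m-1$.

Moreover, as $g\to\infty$, the area measure of $\Sigma_{m,g}$ converges to that of $\mathcal N_m+m\,\mathcal C_m^++m\,\mathcal C_m^-$, and
\[
 \operatorname{Area}(\Sigma_{m,g})=A_m+O(1/g),\qquad 4\pi m<A_m<4\pi(m+2),
\]
where $A_m$ is given by \eqref{eq:Am}.
\end{introtheorem}

We use a cyclic symmetry of high order, as do Fujimori, Rossman, Umehara, Yamada and Yang \cite{FRUYY}. They construct maximal surfaces in Minkowski $3$-space on cyclic coverings of the sphere branched at four points. The order of the covering determines the genus, while the symmetries reduce the period problem to one real equation. The surfaces are then deformed, by means of a small parameter, to surfaces of mean curvature one in de Sitter space. Our construction in $\R^3$ resembles this scheme, and we take the small parameter to be the reciprocal of the order $N$ of the covering. Each new handle then has area $O(N^{-2})$.

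The holomorphic representation formula used for the deformation in \cite{FRUYY} is not available for \cmcone{} surfaces in $\R^3$. In its place we bend a singly periodic minimal surface around a circle and solve an elliptic equation. This technique was introduced by Kapouleas \cite{K3} to desingularize coaxial catenoids; see also Traizet \cite{T}. Our linear analysis uses the Gauss map as in Montiel and Ros \cite{MR}, and parameters at the ends as in \cite{KMP}.

Desingularization by Scherk's surface does not apply to two intersecting unit spheres. The reason is that opposite wings of Scherk's surface have opposite normals, so that the mean curvature would change sign along each sphere. The new ingredient here is a junction whose four wings have \emph{unequal multiplicities} $1,1,m,m$. With it, the corner of a nodoid loop can be balanced by spherical caps.

Theorem~\ref{thm:B} also covers many even genera. The set of $g$ with $\A(g)<4\pi(k+2)$ has lower density at least $1-\prod_{p\leq k}(1-1/p)$, where $p$ runs over the primes, and this tends to $1$ as $k\to\infty$. However, we do not obtain a single bound for all even $g$, and we do not claim that $A_2$ is optimal. Two problems remain:

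\begin{problem}
Is $\A(g)$ bounded on the set of all $g$?
\end{problem}

\begin{problem}
What is the value of $\liminf_{g\to\infty}\A(g)\in[8\pi,A_2]$?
\end{problem}

\section{Preliminaries}\label{sec:prelim}

In this section we collect what we need about rotational surfaces and the Jacobi operator. The mean curvature is the average of the principal curvatures, so that $H=1$ on the unit sphere with its inner normal. We write a point of $\R^3$ as $(r\cos\theta,r\sin\theta,h)$, and use $r+ih$ as a complex coordinate on each meridian half-plane.

\begin{fact}[Delaunay surfaces]\label{fact:del}
Let $\gamma(\sigma)=r+ih$ with $r>0$, and $\psi(\sigma)$, satisfy
\begin{equation}\label{eq:ode}
 \frac{d\gamma}{d\sigma}=re^{i\psi},\qquad \frac{d\psi}{d\sigma}=2r-\sin\psi .
\end{equation}
Then the surface $S(\sigma,\theta)$ obtained by rotating $\gamma$ has the metric $r^2(d\sigma^2+d\theta^2)$, and $H=1$ with respect to the unit normal $\nu=ie^{i\psi}$. The quantity $a=r^2-r\sin\psi$ is constant.
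\end{fact}

Indeed, the principal curvatures are $r^{-1}d\psi/d\sigma$ and $r^{-1}\sin\psi$. The surface is part of a unit sphere if $a=0$, and of a nodoid if $a>0$.

\begin{fact}[see \cite{MR}]\label{fact:jacobi}
Let $Y$ be a minimal immersion into a flat $3$-manifold, with unit normal $\n$ and Gaussian curvature $K$. Under a variation with velocity $\dot Y$, the derivative of $2H$ is $\J\inner{\dot Y}{\n}$, where $\J=\Delta-2K$. Where $K\neq0$, the Gauss map is conformal and
\[
 (\J\varphi)\,dA=(\Delta_{S^2}\varphi+2\varphi)\,dA_{S^2}.
\]
\end{fact}

The next lemma says that, at the scale $\eps r$, a rotational surface is uniformly close to a plane, even near the axis. For a function $f(s,t)$, we denote by $j^2f\in\R^6$ the list of its derivatives of order at most two.

\begin{lemma}\label{lem:graph}
Fix $k\geq1$ and $B>0$. There is a smooth function $\Phi(\eps,\tau,r,\psi;p)$, defined for small $\eps\geq0$, $\tau\in[1/2,2]$, $r\in[0,1]$, $\psi\in\R/2\pi\Z$ and $|p|\leq B$, with the following properties.
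\begin{enumerate}
\item Let $S$ be as in Fact~\ref{fact:del} with $r\leq1$, let $\eps>0$, and let $|j^2f|\leq B$. Then
\[
 X(s,t)=S+\eps r f(s,t)\,\nu\qquad(\sigma=\eps\tau ks,\ \theta=\eps kt)
\]
is an immersion, and $2\eps r(H-1)=\Phi(\eps,\tau,r,\psi;j^2f)$.
\item $\Phi(\eps,\tau,r,\psi;0)=0$.
\item $\Phi(0,\tau,r,\psi;j^2f)$ is twice the mean curvature of $(s,t)\mapsto(\tau ks,kt,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e_1=S_\sigma/r$, $e_2=S_\theta/r$ and $\kappa=2r-\sin\psi$. Then
\begin{alignat*}{3}
 \partial_\sigma e_1&=\kappa\nu,&\qquad \partial_\sigma e_2&=0,&\qquad \partial_\sigma\nu&=-\kappa e_1,\\
 \partial_\theta e_1&=\cos\psi\,e_2,& \partial_\theta e_2&=-\cos\psi\,e_1+\sin\psi\,\nu,& \partial_\theta\nu&=-\sin\psi\,e_2,
\end{alignat*}
and $dr/d\sigma=r\cos\psi$. It follows that
\begin{equation}\label{eq:first}
\begin{aligned}
 X_s/(\eps r)&=\tau k\,e_1+f_s\nu+\eps\tau kf(\cos\psi\,\nu-\kappa e_1),\\
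 X_t/(\eps r)&=k\,e_2+f_t\nu-\eps kf\sin\psi\,e_2 .
\end{aligned}
\end{equation}
After division by $\eps r$, the vectors $X_{ss}$, $X_{st}$, $X_{tt}$ are equal to $f_{ss}\nu$, $f_{st}\nu$, $f_{tt}\nu$ plus $\eps$ times vectors whose components in the frame $(e_1,e_2,\nu)$ are polynomials in $\eps$, $\tau$, $r$, $\cos\psi$, $\sin\psi$, $f$, $f_s$, $f_t$. The vectors \eqref{eq:first} are independent for small $\eps$, and $\eps rH$ is computed from these five vectors by the usual formula. This gives (1) and (3). Statement (2) holds because $S$ has $H=1$.
\end{proof}

We also use the interior and boundary Schauder estimates and elliptic regularity, for which we refer to \cite{GT}.

\section{Rotational surfaces with a singular circle}\label{sec:limit}

In this section we construct the limit which appears in Theorem~\ref{thm:B}. From here on, $m\geq2$ is fixed.

\subsection{The loop of a nodoid}
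For $a>0$, put $R=R_a(\psi)=\sqrt{\sin^2\psi+4a}$. Along the corresponding solution of \eqref{eq:ode},
\begin{equation}\label{eq:nodoid}
 r=\frac{\sin\psi+R}{2},\qquad \frac{d\psi}{d\sigma}=R,\qquad
 \frac{dh}{d\psi}=\frac12\Bigl(\sin\psi+\frac{\sin^2\psi}{R}\Bigr).
\end{equation}
Let $0<\alpha<\pi/2$. Substituting $\pi-\psi$ for $\psi$, we see that the two end points of the arc $\pi-\alpha\leq\psi\leq3\pi/2$ have the same height if and only if
\begin{equation}\label{eq:close}
 I(a,\alpha):=\int_{-\pi/2}^{\alpha}\frac{\sin^2\psi}{R_a(\psi)}\,d\psi-\cos\alpha=0 .
\end{equation}

\begin{lemma}\label{lem:loop}
Equation \eqref{eq:close} has a unique solution $a=a(\alpha)>0$, which is smooth in $\alpha$. The function $\rho(\alpha)=\bigl(\sin\alpha+R_{a(\alpha)}(\alpha)\bigr)/2$ increases from $0$ to $\infty$ on $(0,\pi/2)$, and
\[
 \rho>\sin\alpha,\qquad \rho'>\tfrac12\cos\alpha .
\]
\end{lemma}

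\begin{proof}
We have $\partial_aI<0$ and $\partial_\alpha I>0$. Also $I(0,\alpha)=2-2\cos\alpha>0$, and $I\to-\cos\alpha<0$ as $a\to\infty$. So $a(\alpha)$ exists, is unique and smooth, and $a'>0$. For every $a>0$ we have $I(a,0)<0<I(a,\pi/2)$. Hence $a(\alpha)$, and with it $\rho(\alpha)$, tends to $0$ as $\alpha\to0$ and to $\infty$ as $\alpha\to\pi/2$. Clearly $\rho>\sin\alpha$. Since $a'>0$ and $R=2\rho-\sin\alpha$ at $\psi=\alpha$, we get $\rho'>\rho\cos\alpha/R>\frac12\cos\alpha$.
\end{proof}

Let $(\gamma_1,\psi_1)$, with $\gamma_1=r_1+ih_1$, be the solution of \eqref{eq:ode} with
\[
 \gamma_1(0)=\rho(\alpha),\qquad\psi_1(0)=\pi-\alpha .
\]
We restrict it to $0\leq\sigma\leq\ell(\alpha)$, where the smooth function $\ell(\alpha)$ is defined by $\psi_1(\ell)=3\pi/2$. Then $r_1\leq\rho$, and at $\sigma=\ell$ the curve meets the line $h=0$ orthogonally. The nodoid is symmetric in the plane $h=0$. So $\gamma_1$ and its mirror image form a loop, which is smooth except for a corner at the point $\rho$.

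\subsection{The caps and the balancing condition}
When $\rho(\alpha)<1$, put $\beta(\alpha)=\arcsin\rho(\alpha)\in(\alpha,\pi/2)$. Let $(\gamma_2,\psi_2)$, with $\gamma_2=r_2+ih_2$, be the solution of \eqref{eq:ode} on $0\leq\sigma<\infty$ with $\gamma_2(0)=\rho$ and $\psi_2(0)=\beta$. Explicitly,
\begin{equation}\label{eq:cap}
 r_2=\sin\psi_2,\qquad h_2=\cos\beta-\cos\psi_2,\qquad \tan\frac{\psi_2}2=e^{\sigma}\tan\frac\beta2 .
\end{equation}
It generates a spherical cap of area $2\pi(1+\cos\beta)$, with its pole removed.

Along the circle $r=\rho$, $h=0$, the loop pulls towards the axis, while the cap and its mirror image pull away from it. If the caps have multiplicity $m$, the resulting force is proportional to
\[
 P(\alpha):=\cos\alpha-m\cos\beta(\alpha).
\]

\begin{lemma}\label{lem:period}
The function $P$ has a unique zero $\alpha_0$, and $P'(\alpha_0)>0$.
\end{lemma}

\begin{proof}
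The function $Q(\alpha)=\cos^2\alpha+m^2(\rho^2-1)$ tends to $1-m^2<0$ as $\alpha\to0$, and to $\infty$ as $\alpha\to\pi/2$. By Lemma~\ref{lem:loop},
\[
 Q'>(m^2-2)\sin\alpha\cos\alpha>0 .
\]
So $Q$ has a unique zero, and $\rho<1$ there. Where $\rho<1$ we have $Q=(\cos\alpha+m\cos\beta)P$, and the assertion follows.
\end{proof}

\begin{remark}
For $m=1$ the function $P$ is positive, because $\alpha<\beta$. This is why we need $m\geq2$.
\end{remark}

Put $\beta_0=\beta(\alpha_0)$. For $\alpha=\alpha_0$, we denote by $\mathcal N_m$ the surface generated by the loop, by $\mathcal C_m^+$ the cap, and by $\mathcal C^-_m$ its mirror image.

\section{Proof of the first part of Theorem~\ref{thm:B}}\label{sec:main}

In this section we construct $\Sigma_{m,g}$. The steps are as follows:
\begin{itemize}
\item We write down a singly periodic minimal surface on a four-punctured sphere. Its period condition is the equation $P=0$ (Sections~\ref{sub:min} and \ref{sub:ends}).
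\item For small $\eps>0$, we replace its period by a rotation through $2\pi\eps$, and bend its ends along $\gamma_1$ and $\gamma_2$ (Section~\ref{sub:bend}).
\item We correct the mean curvature, using $P'(\alpha_0)\neq0$ (Section~\ref{sub:solve}).
\item For $\eps=1/N$, we pass to the $N$-fold cyclic covering and close the surface at the axis (Section~\ref{sub:cover}).
\end{itemize}

\subsection{The minimal surface}\label{sub:min}
Let $0<\alpha<\beta<\pi/2$ be any angles with $\cos\alpha=m\cos\beta$. Set
\[
 (v_1,v_2,v_3,v_4)=\bigl(e^{i(\pi-\alpha)},e^{i\beta},e^{i\alpha},e^{i(\pi-\beta)}\bigr),\qquad
 (k_1,k_2,k_3,k_4)=(1,m,-1,-m).
\]
Then
\begin{equation}\label{eq:sum}
 \sum k_j=0,\qquad\sum k_jv_j=2(m\cos\beta-\cos\alpha)=0 .
\end{equation}
On $M=(\C\cup\{\infty\})\setminus\{v_1,\dots,v_4\}$, define $Y=(W,y)\colon M\to\C\times(\R/2\pi\Z)$ by
\begin{equation}\label{eq:tower}
 W(z)=b-\sum k_jv_j\log|z-v_j|,\qquad y(z)=\sum k_j\arg\frac{z-v_j}{i-v_j},
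\end{equation}
where $b$ is a real constant. By \eqref{eq:sum}, both functions are smooth at $z=\infty$.

\begin{lemma}\label{lem:tower}
The map $Y$ is a conformal minimal immersion for the flat metric $|dW|^2+dy^2$. Its Gauss map
\[
 \n=\frac{(2iz,\ |z|^2-1)}{1+|z|^2}
\]
extends to a conformal diffeomorphism of $\C\cup\{\infty\}$ onto $S^2$, and $\n(v_j)=(iv_j,0)$.
\end{lemma}

\begin{proof}
Let $\eta=\sum k_j/(z-v_j)$. By \eqref{eq:sum} and $1/v_j=\bar v_j$, it vanishes at $0$ and is $O(z^{-3})$ at $\infty$. Hence $\eta=cz/\prod(z-v_j)$ with $c\neq0$. Using \eqref{eq:sum} again, we get
\[
 W_z=-\frac{z\eta}2,\qquad (\overline W)_z=-\frac{\eta}{2z},\qquad y_z=\frac{\eta}{2i}.
\]
Thus $W_z(\overline W)_z+y_z^2=0$, so the harmonic map $Y$ is conformal. The induced metric
\[
 \frac{|c|^2(1+|z|^2)^2}{4\prod|z-v_j|^2}\,|dz|^2
\]
is positive definite on $M$, including at $\infty$. The same formulas give $\inner{Y_z}{\n}=0$.
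\end{proof}

Formula \eqref{eq:tower} with weights $\pm1$ and suitable $v_j$ describes Scherk's singly periodic surface (cf.\ \cite{Ka}). From now on, $Y$, $M$ and $v_j$ refer to $(\alpha,\beta)=(\alpha_0,\beta_0)$.

\subsection{Symmetries and ends}\label{sub:ends}
The reflections $\mu_1(z)=1/\bar z$ and $\mu_2(z)=-\bar z$ of $M$ fix $z=i$ and satisfy
\begin{equation}\label{eq:sym}
 Y\circ\mu_1=(W,-y),\qquad Y\circ\mu_2=(\overline W,y).
\end{equation}
The normal $\n$ is transformed by the same ambient reflections. The map $\mu_1$ fixes each $v_j$, and $\mu_2$ exchanges $v_j$ and $v_{j+2}$. We call a function \emph{invariant} if it is unchanged by $\mu_1$ and $\mu_2$.

The function $\Im(\bar v_jW)$ extends smoothly to $v_j$. Since $v_1\notin\R$, we can choose $b$ so that $\Im(\bar v_1W)$ vanishes at $v_1$. Since $v_2\notin i\R$, there is $d_0\in\R$ such that $\Im\bigl(\bar v_2(W-id_0)\bigr)$ vanishes at $v_2$. Put $W_1=0$ and $W_2=id_0$. Near $v_j$ ($j=1,2$), define real functions $s$, $f_j$ and a function $t$ with values in $\R/2\pi\Z$ by
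\begin{equation}\label{eq:end}
 W=W_j+v_j(k_js+if_j),\qquad y=k_jt .
\end{equation}
Then $e^{-s+it}$ is $z-v_j$ times a smooth non-vanishing function. So $(s,t)$ are coordinates on a punctured neighborhood $E_j=\{s\geq s_0\}$ of $v_j$, if $s_0>0$ is large. The function $f_j$ is smooth at $v_j$ and vanishes there. Hence $f_j$ and all its derivatives in $(s,t)$ are $O(e^{-s})$. We take $s_0$ so large that the ends are disjoint and $\inner{\n}{(iv_j,0)}\geq1/2$ on $E_j$. Everything defined on $E_1$ and $E_2$ is carried over to $E_3=\mu_2(E_1)$ and $E_4=\mu_2(E_2)$ by symmetry.

Fix a smooth function $\chi_0\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $V$ be the vector field along $Y$ which is equal to $\n$ outside the ends and to
\[
 \bigl(1-\chi_0(s-s_0)\bigr)\n+\chi_0(s-s_0)\,(iv_j,0)
\]
on $E_j$. Then $\inner V\n\geq1/2$. We put $\chi=\chi_0(s-s_0-1)$ on the ends, and $\chi=0$ elsewhere.

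\begin{definition}
Extend $s$ by the constant $s_0$ outside the ends. Let $\X$ (resp.\ $\Y$) be the Banach space of invariant functions $u$ on $M$ for which
\[
 \|u\|=\sup_{p\in M}e^{s(p)/2}\,\|u\|_{C^{l,1/2}(B(p))}<\infty
\]
with $l=2$ (resp.\ $l=0$). Here $B(p)$ is the geodesic ball of radius $1$ about $p$. Let $M_L$ be obtained from $M$ by removing the parts $\{s>L\}$ of $E_1$ and $E_3$. The spaces $\X_L$ and $\Y_L$ are defined in the same way on $M_L$, and
\[
 \X_L^{0}=\{u\in\X_L\,;\,u_s=0\text{ on }\partial M_L\}.
\]
\end{definition}

\subsection{Bending the ends}\label{sub:bend}
Let $q=(\alpha,d)$ be a parameter close to $q_0=(\alpha_0,d_0)$. We write $\rho=\rho(\alpha)$, and take the curves $\gamma_1$, $\gamma_2$ of Section~\ref{sec:limit} for this $\alpha$. For small $\eps>0$, set
\[
 L=\ell(\alpha_0)/\eps,\qquad \tau_1=\ell(\alpha)/\ell(\alpha_0),\qquad\tau_2=1 .
\]
We map $(W,y)$ to the point of $\R^3$ given by
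\begin{equation}\label{eq:Psi}
 r+ih=\rho(1+\eps W),\qquad\theta=\eps y ,
\end{equation}
which is defined up to rotations through multiples of $2\pi\eps$. The Euclidean metric pulls back to $(\rho\eps)^2g_\eps$, where
\[
 g_\eps=|dW|^2+(1+\eps\Re W)^2dy^2 .
\]
So we seek a surface of mean curvature $\rho\eps$ with respect to $g_\eps$.

For a function $f$ on $E_j\cap M_L$ ($j=1,2$), put
\begin{equation}\label{eq:Z}
 Z_j[f]=W_j(q)+\frac{\gamma_j(\sigma)-\rho}{\rho\eps}+\frac{r_j(\sigma)}{\rho}\,ie^{i\psi_j(\sigma)}f,
 \qquad\sigma=\eps\tau_jk_js,
\end{equation}
where $W_1(q)=0$ and $W_2(q)=id$. The image of $(Z_j[f],k_jt)$ under \eqref{eq:Psi} is, up to a vertical translation, the map $X$ of Lemma~\ref{lem:graph} for the curve $\gamma_j$. On compact sets, \eqref{eq:Z} extends smoothly to $\eps=0$, where it becomes
\begin{equation}\label{eq:Z0}
 Z_j[f]=W_j(q)+e^{i\psi_j(0)}(\tau_jk_js+if).
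\end{equation}

For $u\in\X_L$, we define a map $Y_{\eps,q,u}$ on $M_L$. Where $\chi=0$, it is $Y+uV$. On $E_j\cap\{s\geq s_0+1\}$ ($j=1,2$), it is
\[
 \Bigl((1-\chi)(W+iv_ju)+\chi\,Z_j[f_j+u],\ y\Bigr),
\]
and on $E_3$ and $E_4$ it is determined by symmetry. This map satisfies \eqref{eq:sym}. For $\eps=0$ and $u\in\X$ it is defined on all of $M$, and $Y_{0,q_0,u}=Y+uV$ by \eqref{eq:end} and \eqref{eq:Z0}.

If $\eps$, $|q-q_0|$ and $\|u\|$ are small, then $Y_{\eps,q,u}$ is an immersion into the region $1+\eps\Re W>0$. This follows by continuity on the compact set $\{s\leq s_0+3\}$, and from Lemma~\ref{lem:graph} on the rest. Let $H_\eps$ be its mean curvature for the metric $g_\eps$, with respect to the unit normal which is close to $\n$ on this compact set. Since $\n(v_j)=(iv_j,0)$, this normal lies on the side of $\nu$ along the ends. We set
\[
 \F_\eps(u,q)=2\omega\,(H_\eps-\rho\eps),
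\]
where $\omega=1-\chi+\chi r_j(\sigma)/\rho>0$ on the ends and $\omega=1$ elsewhere. The function $\F_\eps(u,q)$ is invariant, and $\F_0(0,q_0)=0$. On $E_j\cap\{s\geq s_0+2\}$, Lemma~\ref{lem:graph} with $k=k_j$ gives
\begin{equation}\label{eq:Fend}
 \F_\eps(u,q)=\Phi\bigl(\eps,\tau_j,r_j(\sigma),\psi_j(\sigma);\,j^2(f_j+u)\bigr).
\end{equation}

\subsection{Solving the equation}\label{sub:solve}
Below, $C$ denotes constants which are independent of $\eps$ and $L$.

\begin{proposition}\label{prop:solve}
For every sufficiently small $\eps>0$, there exist $u\in\X_L$ and $q$ with $\|u\|+|q-q_0|\leq C\eps$ such that
\[
 \F_\eps(u,q)=0\ \text{ on } M_L,\qquad (f_1+u)_s=0\ \text{ on }\partial M_L .
\]
\end{proposition}

We prepare three claims.

\begin{claim}\label{cl:1}
On a ball of fixed radius about $(0,q_0)$, the maps $\F_\eps$ and $\F_0$ from $\X_L\times\R^2$ to $\Y_L$ are of class $C^2$, and
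\[
 \|\F_\eps-\F_0\|+\|D\F_\eps-D\F_0\|\leq C\eps,\qquad \|D\F_0\|+\|D^2\F_0\|\leq C .
\]
The second estimate also holds for $\F_0$ as a map from $\X\times\R^2$ to $\Y$.
\end{claim}

\begin{proof}
On $\{s\leq s_0+3\}$, the value of $\F_\eps(u,q)$ is a smooth function of the point, of $(\eps,q)$ and of the $2$-jet of $u$, up to and including $\eps=0$. This gives the estimates there.

On the remaining part we use \eqref{eq:Fend}. The functions $r_j(\eps\tau_jk_js)$ and $\psi_j(\eps\tau_jk_js)$ are bounded together with their derivatives in $s$ and $\alpha$, uniformly in $\eps$. For $j=1$ this holds because $\eps s\leq\ell(\alpha_0)$, and for $j=2$ it follows from \eqref{eq:cap}. By Lemma~\ref{lem:graph}, we can write
\[
 \Phi(\eps,\tau,r,\psi;p)=\bigl(\Phi_0(\tau;p)+\eps\,\Phi_1(\eps,\tau,r,\psi;p)\bigr)\cdot p
\]
with smooth $\R^6$-valued functions $\Phi_0$ and $\Phi_1$. We substitute $p=j^2(f_j+u)$. Each term of this expression, and of its derivatives in $(u,q)$, is the product of a factor which is bounded in $C^{0,1/2}$ and a component of either $j^2(f_j+u)$ or the $2$-jet of a variation of $u$. The latter factor carries the weight $e^{-s/2}$, and the estimates follow.
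\end{proof}

Let $D$ denote the derivative of $\F_0$ at $(0,q_0)$. It is given by the same differential expression on $M$ and on $M_L$.

\begin{claim}\label{cl:2}
The operator $D\colon\X\times\R^2\to\Y$ is an isomorphism.
\end{claim}

\begin{proof}
By Fact~\ref{fact:jacobi},
\[
 D(u,\dot\alpha,\dot d)=\J\bigl(\inner V\n u+\dot\alpha\,\varphi_1+\dot d\,\varphi_2\bigr),
\]
where $\varphi_1$ and $\varphi_2$ are the normal components of the derivatives of $Y_{0,q,0}$ at $q_0$ with respect to $\alpha$ and $d$. Multiplication by $\inner V\n$ is an automorphism of $\X$.

Let $\widehat\X$ be the space of invariant functions $\varphi$ which, up to an element of $\X$, are equal to $\chi\,(a_js+b_j)$ on $E_j$ ($j=1,2$) for some constants $a_j$, $b_j$. The map $\varphi\mapsto(a_1,a_2,b_1,b_2)$ identifies $\widehat\X/\X$ with $\R^4$. Recall that $\psi_1(0)=\pi-\alpha$, that $\psi_2(0)=\beta(\alpha)$, and that $\n=(iv_j,0)+O(e^{-s})$ on $E_j$. Differentiating \eqref{eq:Z0}, we find that $\varphi_1$ and $\varphi_2$ lie in $\widehat\X$, with the coefficients listed in the table below.

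Next we give two invariant solutions of $\J\varphi=0$ in $\widehat\X$. The first is $\varphi_3=\inner{\n}{(1,0)}$, whose value at $v_j$ is $\Re(iv_j)$. For the second, we vary the minimal surface \eqref{eq:tower} along the curve $\cos\alpha=m\cos\beta$, with $b$ fixed and with velocity $(\dot\alpha,\dot\beta)=(m\sin\beta_0,\sin\alpha_0)$. Put $\varphi_4=\inner{\dot Y}{\n}$. Near $v_j$,
\[
 \dot Y=-k_j\bigl(\dot v_j\log|z-v_j|,\,0\bigr)
 +k_j\Bigl(v_j\Re\frac{\dot v_j}{z-v_j},\ -\Im\frac{\dot v_j}{z-v_j}\Bigr)+O(1).
\]
The middle term is orthogonal to $\n(v_j)$, so its normal component is bounded. Also $\dot v_1=-i\dot\alpha v_1$ and $\dot v_2=i\dot\beta v_2$. Thus $\varphi_4=-\dot\alpha s+O(1)$ on $E_1$, and $\varphi_4=m\dot\beta s+O(1)$ on $E_2$. By Proposition~\ref{prop:jacobi}\,(1) in the appendix, $\varphi_4\in\widehat\X$. We obtain:
\[
\begin{array}{|c||c|c|c|c|}
\hline
 &a_1&a_2&b_1&b_2\\ \hline\hline
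 \varphi_1&-1&m\beta'(\alpha_0)&0&0\\ \hline
 \varphi_2&0&0&0&\cos\beta_0\\ \hline
 \varphi_3&0&0&-\sin\alpha_0&-\sin\beta_0\\ \hline
 \varphi_4&-m\sin\beta_0&m\sin\alpha_0&*&*\\ \hline
\end{array}
\]
Since $P'=-\sin\alpha+m\beta'\sin\beta$, the determinant of this matrix is
\[
 \pm\,m\,P'(\alpha_0)\sin\alpha_0\cos\beta_0,
\]
which is not zero by Lemma~\ref{lem:period}. Therefore
\[
 \widehat\X=\X\oplus\R\varphi_1\oplus\R\varphi_2\oplus\R\varphi_3\oplus\R\varphi_4 .
\]
By Proposition~\ref{prop:jacobi}\,(2) and (3), the map $\J\colon\widehat\X\to\Y$ is onto, and its kernel is exactly $\R\varphi_3\oplus\R\varphi_4$. So $D$ is bijective. It is bounded by Claim~\ref{cl:1}, and hence has a bounded inverse.
\end{proof}

\begin{claim}\label{cl:3}
For large $L$, the operator $D\colon\X^0_L\times\R^2\to\Y_L$ has a linear right inverse $G_L$ with $\|G_L\|\leq C$.
\end{claim}

\begin{proof}
Let $\xi\in\Y_L$. Extend it by reflection in $s=L$, and cut it off within $L\leq s\leq L+1$. This gives $\tilde\xi\in\Y$ with $\|\tilde\xi\|\leq C\|\xi\|$. Put $(u,\dot q)=D^{-1}\tilde\xi$. On $E_1$, write $u_s(L,t)=\sum c_le^{ilt}$. The $C^{1,1/2}$-norm of this function is at most $Ce^{-L/2}\|\xi\|$. For $s\leq L$, set
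\[
 w=c_0(s-L)+\sum_{l\neq0}\frac{c_l}{|l|}\,e^{|l|(s-L)}e^{ilt}.
\]
Then $w_{ss}+w_{tt}=0$, the function $w$ is unchanged by $\mu_1$, and $w_s=u_s$ at $s=L$. By the Schauder estimates for the Neumann problem, the $C^{2,1/2}$-norm of $w$ on a unit ball about $(s,t)$ is at most
\begin{equation}\label{eq:w}
 Ce^{-L/2}(1+L-s)\|\xi\| .
\end{equation}
We extend $\chi w$ by symmetry to $E_3$, and by zero elsewhere. Since $(1+x)e^{-x/2}$ is bounded for $x\geq0$, we have $\|\chi w\|\leq C\|\xi\|$. Thus
\[
 G'\xi:=(u-\chi w,\ \dot q)\in\X_L^0\times\R^2
\]
defines a linear map with $\|G'\|\leq C$.

On $E_1$, the operator $D(\,\cdot\,,0)$ differs from $\partial_s^2+\partial_t^2$ by an operator whose coefficients are $O(e^{-s})$ with all derivatives. So \eqref{eq:w} gives
\[
 \|DG'\xi-\xi\|=\|D(\chi w,0)\|\leq C(1+L)e^{-L/2}\|\xi\| .
\]
For large $L$ we can therefore take $G_L=G'(DG')^{-1}$.
\end{proof}

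\begin{proof}[Proof of Proposition~\ref{prop:solve}]
Let $u_L=-\chi_0(s-L+2)f_1$ on $E_1\cup E_3$, and $u_L=0$ elsewhere. Then $f_1+u_L$ vanishes near $\partial M_L$, and $\|u_L\|\leq Ce^{-L/2}\leq C\eps$. For small $\xi\in\Y_L$, put
\[
 T(\xi)=\xi-\F_\eps\bigl((u_L,q_0)+G_L\xi\bigr).
\]
By Claim~\ref{cl:1} and $\F_0(0,q_0)=0$, there is a constant $C_1$ with $\|T(0)\|\leq C_1\eps$. Since $DG_L$ is the identity, the derivative of $T$ at $\xi$ is $(D-D\F_\eps)G_L$, where $D\F_\eps$ is evaluated at $(u_L,q_0)+G_L\xi$. By Claims~\ref{cl:1} and \ref{cl:3}, its norm is at most $C(\eps+\|\xi\|)$. Hence, for small $\eps$, the map $T$ is a contraction of the ball $\|\xi\|\leq2C_1\eps$ into itself. If $\xi$ is its fixed point, then $(u,q)=(u_L,q_0)+G_L\xi$ has the required properties.
\end{proof}

\subsection{The cyclic covering}\label{sub:cover}
Let $g\equiv1\pmod m$ be large. Put $N=g+m-1$, which is a multiple of $m$, and $\eps=1/N$. Take $(u,q)$ as in Proposition~\ref{prop:solve}, and write $Y_{\eps,q,u}=(\widetilde W,\tilde y)$.

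First we join $E_1$ to $E_3$. At $s=L$ we have $\sigma=\ell(\alpha)$, so $h_1=0$ and $ie^{i\psi_1}=1$. Thus $\widetilde W$ is real on $\partial M_L$. By \eqref{eq:sym}, the map $Y_{\eps,q,u}$ descends to the surface $M'$ obtained from $M_L$ by identifying each $p\in\partial M_L$ with $\mu_2(p)$. This surface is a torus with two punctures, which correspond to $E_2$ and $E_4$.

Near the identified circle, the image under \eqref{eq:Psi} is the normal graph over the nodoid of the even extension of $\eps r_1(f_1+u)$. The $s$-derivative of this function vanishes at $s=L$, because $dr_1/d\sigma=0$ there. So the even extension is of class $C^2$. The normals on the two sides agree, and $H=1$ across the circle.

Next, consider the $N$-fold cyclic covering
\[
 \widehat M=\{(p,\theta)\in M'\times(\R/2\pi\Z)\,;\,N\theta=\tilde y(p)\}
\]
of $M'$. It is connected, since $\tilde y$ has degree $k_1=1$ along a circle $s=\mathrm{const}$ in $E_1$. Formula \eqref{eq:Psi} defines a single-valued, two-sided immersion of $\widehat M$ into $\R^3$ with $H=1$. The covering transformations act as the rotations through multiples of $2\pi/N$.

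Finally we close the surface at the axis. Along a circle $s=\mathrm{const}$ in $E_2$, the degree of $\tilde y$ is $m$, which divides $N$. So the preimage of $E_2$ has $m$ components, and each of them winds exactly once around the axis. For $s\geq s_0+2$, each component is thus the normal graph of a single-valued function
\[
 \lambda=\eps r_2(f_2+u)
\]
over a punctured neighborhood of the pole of a unit sphere. Keep $N$ fixed. By \eqref{eq:cap}, $r_2$ is comparable to $e^{-ms/N}$. So $\lambda$ and its derivatives in $(s,t)$ of order at most two are $O\bigl(r_2^{1+N/(2m)}\bigr)$. In Cartesian coordinates at the pole, its derivatives of order $l\leq2$ are then $O\bigl(r_2^{1-l+N/(2m)}\bigr)$. If $N>2m$, it follows that $\lambda$ extends across the pole as a $C^2$ function. The graph is immersed there, and $H=1$ by continuity. The same holds for $E_4$.

Adding these $2m$ points to $\widehat M$, we obtain a closed, connected, oriented $C^2$ immersed surface $\Sigma_{m,g}$ with $H=1$. It is smooth by elliptic regularity, applied to its local representations as graphs. Its Euler characteristic is $-2N+2m$, so its genus is $N-m+1=g$. This proves the first part of Theorem~\ref{thm:B}.

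\section{Proof of the second part of Theorem~\ref{thm:B}}\label{sec:area}

In this section we identify the limit of $\Sigma_{m,g}$ and estimate its area.

\subsection{Convergence}
The part of $\Sigma_{m,g}$ lying over $\{s\leq s_0+2\}$ consists of $N$ pieces of area $O(\eps^2)$. So its area is $O(\eps)$. On the rest of $E_j$, equation \eqref{eq:first} shows that the area element is
\[
 (\eps k_jr_j)^2\bigl(\tau_j+O(e^{-s/2})\bigr)\,ds\,dt,
\]
uniformly in $\eps$. Summing over the $N$ sheets and substituting $\sigma=\eps\tau_jk_js$, we find that the area over $E_j$ is
\[
 2\pi k_j\int r_j^2\,d\sigma+O(\eps),
\]
where the integral is taken over the domain of $\gamma_j$. The main term is $k_j$ times the area of the surface generated by $\gamma_j$.

Corresponding points of the two surfaces are at distance $O(\eps)$, and $\theta$ covers the circle $k_j$ times. So the same computation applies to the integral of any continuous function on $\R^3$. Since $\alpha-\alpha_0=O(\eps)$, the area measures converge as asserted, and $\operatorname{Area}(\Sigma_{m,g})=A_m+O(1/g)$ with
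\[
 A_m=\operatorname{Area}(\mathcal N_m)+2m\operatorname{Area}(\mathcal C_m^+).
\]

\subsection{The area of the limit}
The following lemma completes the proof of Theorem~\ref{thm:B}.

\begin{lemma}
With $a=a(\alpha_0)$, it holds that
\begin{equation}\label{eq:Am}
 A_m=4\pi m+3\pi\cos\alpha_0+\pi\int_{-\pi/2}^{\alpha_0}\sqrt{\sin^2\psi+4a}\;d\psi .
\end{equation}
In particular, $4\pi m<A_m<4\pi(m+2)$.
\end{lemma}

\begin{proof}
The caps contribute $4\pi m(1+\cos\beta_0)=4\pi m+4\pi\cos\alpha_0$. By \eqref{eq:nodoid} and \eqref{eq:close},
\begin{align*}
 \operatorname{Area}(\mathcal N_m)&=4\pi\int_{-\pi/2}^{\alpha_0}\frac{r^2}{R}\,d\psi
 =\pi\int_{-\pi/2}^{\alpha_0}\Bigl(\frac{\sin^2\psi}{R}+2\sin\psi+R\Bigr)d\psi\\
 &=-\pi\cos\alpha_0+\pi\int_{-\pi/2}^{\alpha_0}R\,d\psi .
\end{align*}
This proves \eqref{eq:Am}, and the lower bound is then clear.

Put $x=2\alpha_0/\pi\in(0,1)$. Since $\rho(\alpha_0)<1$, we have
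\[
 a=\rho(\rho-\sin\alpha_0)<1-\sin\alpha_0\leq1-x .
\]
Hence
\[
 \int_{-\pi/2}^{\alpha_0}R\,d\psi\leq\frac\pi2(1+x)\sqrt{5-4x}\leq\frac{3\sqrt3}{4}\pi<5,
\]
because the middle expression is largest at $x=1/2$. Therefore $A_m<4\pi m+8\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The lower bound was explained in the introduction. Theorem~\ref{thm:B} with $m=2$ gives $\A(g)\leq A_2+O(1/g)<16\pi$ for all large odd $g$. For each of the finitely many remaining odd $g$, the number $\A(g)$ is finite, since closed \cmcone{} surfaces of genus one \cite{W} and of every genus $g\geq3$ \cite{K1} exist.
\end{proof}

\appendix
\section{The Jacobi operator of the minimal surface}

In this appendix we prove the facts about $\J$ which were used in Claim~\ref{cl:2}. The arguments are of a standard kind (cf.\ \cite{MR,KMP}).

\begin{lemma}\label{lem:cyl}
Let $\varphi$ be a $C^2$ function on $[s_0,\infty)\times(\R/2\pi\Z)$ with $\varphi=O(s)$ and $\varphi_{ss}+\varphi_{tt}=O(e^{-s/2})$. Then $\varphi=as+b+O(e^{-s/2})$ for some constants $a$ and $b$.
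\end{lemma}

\begin{proof}
The Fourier coefficients $\hat\varphi_l(s)$ satisfy $|\hat\varphi_l''-l^2\hat\varphi_l|\leq Ce^{-s/2}$, with $C$ independent of $l$. For $l=0$, we integrate twice. For $l\neq0$, the coefficient grows at most linearly, so the maximum principle applied to its real and imaginary parts gives
\[
 |\hat\varphi_l(s)|\leq C'\Bigl(e^{-|l|(s-s_0)}+\frac{e^{-s/2}}{l^2-1/4}\Bigr),
\]
with $C'$ independent of $l$. The sum over $l\neq0$ is $O(e^{-s/2})$ for $s\geq s_0+1$.
\end{proof}

By \eqref{eq:end}, on $E_j$ the operator $\J$ differs from $k_j^{-2}(\partial_s^2+\partial_t^2)$ by an operator whose coefficients are $O(e^{-s})$ with all derivatives. In particular, $\J$ maps $\widehat\X$ into $\Y$.

\begin{proposition}\label{prop:jacobi}
The following hold{\rm:}
\begin{enumerate}
\item If $\varphi$ is invariant, $\varphi=O(s)$ and $\J\varphi\in\Y$, then $\varphi\in\widehat\X$.
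\item The map $\J\colon\widehat\X\to\Y$ is onto.
\item Its kernel has dimension at most two.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By the Schauder estimates, the local $C^{2,1/2}$-norms of $\varphi$ are $O(s)$. So the local $C^{0,1/2}$-norms of $\varphi_{ss}+\varphi_{tt}$ are $O(e^{-s/2})$. Lemma~\ref{lem:cyl}, followed by the Schauder estimates for $\varphi-as-b$, gives the assertion.

For (2) and (3), we identify $M\cup\{v_1,\dots,v_4\}$ with $S^2$ by the Gauss map. The kernel of $\Delta_{S^2}+2$ is spanned by the three components of $\n$. One of them is the invariant function $\varphi_3$, which is negative at every $v_j$. Each of the other two is odd under $\mu_1$ or $\mu_2$. Hence an invariant distribution on $S^2$ lies in the image of $\Delta_{S^2}+2$ if and only if it annihilates $\varphi_3$. Let $\delta_j$ denote the Dirac measure at $v_j$.

(2) Let $\xi\in\Y$. The density of $\xi\,dA$ with respect to $dA_{S^2}$ is $O(|z-v_j|^{-3/2})$ near $v_j$, so it belongs to $L^{5/4}(S^2)$. Choose $c\in\R$ so that $\xi\,dA+c\sum\delta_j$ annihilates $\varphi_3$. Then there is a distribution $\varphi$ with
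\[
 (\Delta_{S^2}\varphi+2\varphi)\,dA_{S^2}=\xi\,dA+c\sum\delta_j ,
\]
and by averaging we may take it to be invariant. Near $v_j$ it is a multiple of $\log|z-v_j|$ plus a function in the Sobolev space $W^{2,5/4}$, and such a function is continuous. So $\varphi=O(s)$. By Fact~\ref{fact:jacobi}, $\J\varphi=\xi$ on $M$, and (1) shows that $\varphi\in\widehat\X$.

(3) Let $\varphi\in\widehat\X$ satisfy $\J\varphi=0$. It is invariant and has at most logarithmic singularities on $S^2$. Hence
\[
 (\Delta_{S^2}\varphi+2\varphi)\,dA_{S^2}=c_1(\delta_1+\delta_3)+c_2(\delta_2+\delta_4)
\]
for some constants $c_1$ and $c_2$. Pairing with $\varphi_3$ gives $c_1\sin\alpha_0+c_2\sin\beta_0=0$, so $(c_1,c_2)$ lies on a fixed line. If $c_1=c_2=0$, then $\varphi$ is a multiple of $\varphi_3$. Thus the kernel has dimension at most two.
\end{proof}

\end{document}
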